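\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\be}{\mathbf e}
\newcommand{\bs}{\backslash}
\newcommand{\bG}{\overline\Gamma}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{An exact form of Hirzebruch-Mumford proportionality
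for arbitrary arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an exact formula for the dimension of the space
$S_k(\Gamma,\chi)$ of cusp forms, for every arithmetic group $\Gamma$
acting on a bounded symmetric domain, every character of finite order and
every weight above the canonical one. The group may have torsion and any
rational rank. The formula consists of Hirzebruch-Mumford volumes of fixed
loci, together with one zeta value for each boundary component. We work out
its terms for lattices of signature $(2,n)$.
\end{abstract}

\section{Introduction}

Let $L$ be a lattice of signature $(2,n)$. Gritsenko, Hulek and Sankaran
\cite{GHS} expressed the Hirzebruch-Mumford volume of $\Orth(L)$ in terms of
local densities. For arithmetic $\Gamma\subset\Orth^+(L)$, and weights of
the right parity, they thereby made explicit the estimate
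\begin{equation}\label{GHS}
\dim S_k(\Gamma,\chi)=\frac2{n!}\vol_{HM}(\Gamma)k^n+O(k^{n-1}).
\end{equation}
Our purpose is to replace (\ref{GHS}) by an identity. The difficulty is
that the groups arising from moduli problems contain reflections and other
elements of finite order, whose fixed loci run into the cusps.

For compact quotients exact formulae go back to Selberg, Hirzebruch and
Langlands \cite{La}. Zeta values first appeared as cusp contributions in
Shimizu's work on Hilbert modular groups \cite{Shm}, and then in the work of
Morita and Shintani \cite{Sh1} on Siegel modular groups. Satake and Ogata
\cite{SO} and Ibukiyama \cite{Ib} proposed such a connection for other
domains. The closest result to ours is that of Wakatsuki \cite{Wa}, who
proved a formula of this kind for neat Siegel modular groups of any degree.
With torsion, there are formulae for particular groups, such as Hashimoto's
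in degree two \cite{Ha}, and there is Ta\"\i bi's algorithm for split
classical groups of level one \cite{Ta}. Among general results, Arthur's
formula \cite{Ar2} counts all the discrete series in a packet together. Peng
\cite{Pe} separates them for regular parameters, in terms of endoscopic
transfers, and Stern \cite{St} studies Lefschetz numbers on arithmetic
varieties by index theory. The toroidal approach for $\Orth(2,n)$ is
described by Fiori \cite{Fi}, who does not arrive at a complete formula.

Let $\Gamma$ be any arithmetic group acting on a bounded symmetric domain
$\cD$, and let $p$ be the weight of the canonical bundle. At a rational
boundary component $F$, a cusp form has a Fourier-Jacobi expansion whose
indices $\xi$ run through a set $\Xi_F$. Write $\Ell_k(\cD)$ for the value
that the holomorphic Lefschetz formula would give for the dimension if there
were no boundary. It is a finite combination of Hirzebruch-Mumford volumes
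of fixed loci. Write $\Ell_k(F,\xi)$ for the same quantity for Jacobi forms
of index $\xi$ on $F$. Our main formula (Theorem~\ref{main}) states that for
all $k>p$
$$
\dim S_k(\Gamma,\chi)=\Ell_k(\cD)+\sum_{F\bmod\Gamma}\
\Bigl(\sum_{\xi\in\Xi_F/\Gamma_F}\Ell_k(F,\xi)\,\nu_F^*(\xi)^{-s}
\Bigr)\Big|_{s=0}.
$$
Here $F$ runs through the proper rational boundary components, and $\nu_F^*$
is the norm function of the cone containing $\Xi_F$. Each Dirichlet series
continues to a function that is regular at $s=0$. We do not assume that
$\Gamma$ is neat, irreducible or a congruence group. The range of weights is
best possible: for $\mathrm{SL}(2,\ZZ)$ and $k=p=2$ the right hand side is
$-1$.

For $\Orth(2,n)$ we reduce the contributions of the interior and of the
boundary curves to finite sums of volumes and Bernoulli polynomials. The
boundary points contribute values of zeta functions of Lorentzian lattices.
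In rank at least $4$ we express these through volumes and local densities.
We do not evaluate them in general in rank $3$, nor do we treat vector
valued weights or Hecke operators.

The dimension is a quasi-polynomial in $k$, so it is enough to compute it up
to $o(1)$. (Polynomiality is used to lower the weight in \cite{Wa},
following Ibukiyama. For large weight Bergman kernels at the cusps of a
curve see \cite{AMM}.) As $k$ grows, Godement's kernel \cite{Go} sees only
group elements that move a point very little. We truncate its integral by a
form of the partitions of Arthur \cite{Ar1}, Grayson \cite{Gr} and Saper
\cite{Sap}. We then show that every unwanted term is a nonconstant
exponential in the truncation parameters, and so need not be computed.

Section~\ref{sec2} deals with elliptic elements, and Section~\ref{sec3} with
the boundary and its zeta functions. The main formula is proved in
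Section~\ref{sec4} and applied to orthogonal groups in Section~\ref{sec5}.

\section{Proportionality and elliptic elements}\label{sec2}

Let $G$ be a linear algebraic group over $\QQ$ with semisimple identity
component, whose symmetric space $\cD$ is Hermitian of dimension $n$. Let
$\Gamma\subset G(\QQ)$ be an arithmetic group acting holomorphically, and
$\chi$ a character of $\Gamma$ of finite order. Let $\cL$ be a Hermitian
holomorphic line bundle on $\cD$ with an action of $\Gamma G(\RR)^\circ$,
such that $\cL^p\cong K_\cD$ as $G(\RR)^\circ$-bundles. Then
$S_k(\Gamma,\chi)$ is the space of cuspidal sections $f$ of $\cL^k$ with
$\gamma^*f=\chi(\gamma)f$. For large $k$, cuspidal is equivalent to square
integrable.

Integrals over quotients are orbifold integrals: we divide by the order of
the kernel of the action. We write $\be(x)=e^{2\pi ix}$ and denote
centralisers by $Z(\cdot)$. The letters $c,C$ denote positive constants
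independent of $k$. A \emph{quasi-polynomial} is a polynomial with periodic
coefficients. We use freely that an arithmetic subgroup of any linear
algebraic group is virtually torsion free and has finitely many conjugacy
classes of elements of finite order \cite[Ch.~4]{PR}.

\begin{lemma}\label{quasi}
For $k>p$ the dimension of $S_k(\Gamma,\chi)$ is a quasi-polynomial in $k$.
\end{lemma}
\begin{proof}
Choose a neat normal subgroup $\Gamma'\subset G(\RR)^\circ\cap\ker\chi$ of
finite index. Choose a smooth projective toroidal compactification $X$ of
$\Gamma'\bs\cD$ on which $\Gamma/\Gamma'$ acts, with boundary $B$. The
bundle $\cL$ extends to a nef and big bundle, $K_X=\cL^p(-B)$, and
$S_k(\Gamma')=H^0(X,\cL^k(-B))$ \cite{AMRT,Mu}. For $k>p$ the higher
cohomology vanishes by Kawamata-Viehweg. By the holomorphic Lefschetz
formula, the trace of each element of $\Gamma/\Gamma'$ is then a
quasi-polynomial.
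\end{proof}

We need the elliptic terms on the boundary components as well as on $\cD$.
So let $Y$ be any bounded symmetric domain, possibly a point. Let
$\cV_k=\CC^m\otimes\mathcal A_1^k\otimes\mathcal A_0$, where the
$\mathcal A_i$ are Hermitian line bundles with invariant curvature and
$\mathcal A_1$ is positive. For an automorphism $\gamma$ of $(Y,\cV_k)$ put
\begin{equation}\label{kernel}
K_\gamma(z)=\sum_f\langle\gamma^*f(z),f(z)\rangle,
\end{equation}
where $f$ runs through an orthonormal basis of the holomorphic $L^2$
sections on $Y$. The explicit form of the Bergman kernel \cite{FK} gives,
for large $k$,
\begin{equation}\label{decay}
|K_\gamma(z)|\le Cmk^{\dim Y}\exp\bigl(-ck\min(d,d^2)\bigr),
\qquad d=d(z,\gamma z).
\end{equation}
If $\gamma$ normalises a discrete group $\Lambda$, then
$\sum_{\delta\in\Lambda}K_{\gamma\delta}$ converges absolutely. It equals
the right hand side of (\ref{kernel}) formed with the holomorphic $L^2$
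sections on $\Lambda\bs Y$ (Godement's formula \cite{Go}). On $\cD$ we
always include the factor $\chi(\gamma)^{-1}$ in $K_\gamma$.

Let $\Lambda$ be an arithmetic group acting on $(Y,\cV_k)$, and let
$\sigma\in\Lambda$ have finite order. Its fixed locus $Y^\sigma$ is a
bounded symmetric domain, with normal bundle $\mathcal N$ say, on which
$Z(\sigma)$ acts as an arithmetic lattice. Using invariant Chern forms, put
$$
I(\sigma)=\int_{Z(\sigma)\bs Y^\sigma}
\frac{\ch_\sigma(\cV_k)\td(Y^\sigma)}{\ch_\sigma(\lambda_{-1}\mathcal N^*)},
\qquad
\Ell(\Lambda,\cV_k)=\sum_\sigma I(\sigma).
$$
The sum is over the conjugacy classes of elements of finite order. By
proportionality, $I(\sigma)$ is the signed Hirzebruch-Mumford volume of
$Z(\sigma)$ times the same characteristic number on the compact dual of
$Y^\sigma$.

The next lemma is due to Langlands \cite{La} and Hirzebruch for connected
groups. We give the heat kernel proof, which does not need connectedness.

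\begin{lemma}\label{elliptic}
For large $k$ we have $\int_{Z(\sigma)\bs Y}K_\sigma=I(\sigma)$. The
integral of $|K_\sigma|$ over the points at distance at least $R\ge0$ from a
base point of $Z(\sigma)\bs Y$ is $O(mk^{\dim Y}e^{-cR})$.
\end{lemma}
\begin{proof}
On the factor $\CC^m$ the element $\sigma$ acts by a holomorphic unitary
matrix, which is constant. So we may take $m=1$. The real centraliser of
$\sigma$ is transitive on $Y^\sigma$. Hence our integrals are
$\vol(Z(\sigma)\bs Y^\sigma)$ times integrals over one normal fibre. Since
the curvature is nonpositive, $d(z,\sigma z)\ge c\,d(z,Y^\sigma)$. The
second assertion follows from (\ref{decay}) and the exponential decay of
volume in Siegel sets.

Let $\Box$ be the Kodaira Laplacian on $\cV_k$-valued $(0,*)$-forms. By the
Bochner-Kodaira formula its kernel lies in degree $0$, and its nonzero
spectrum is bounded below by some $\omega\ge ck$. Let $I_t$ be the integral
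over $Z(\sigma)\bs Y$ of the pointwise supertrace of $\sigma^*e^{-t\Box}$.
This is an orbital integral, convergent by the Gaussian bound. Orbital
integrals vanish on supercommutators, so $I_t$ is independent of $t$. As
$t\to0$ it tends to $I(\sigma)$, by the local equivariant index theorem
\cite[Ch.~6]{BGV}. For $t\ge1$ the kernel of $\Box e^{-t\Box}$ at distance
$d$ is both $O(e^{-\omega t})$ and $O(e^{-d^2/5t})$, hence
$O(e^{-\omega t/4-c\sqrt\omega d})$. For large $k$ this beats the growth of
volume, so $I_t\to\int K_\sigma$ as $t\to\infty$.
\end{proof}

\section{Boundary components}\label{sec3}

\subsection{Cones and heights}

We recall the structure theory from \cite[Ch.~III]{AMRT} and
\cite[Ch.~III]{Sat}. By a \emph{component} we mean a rational boundary
component or $\cD$ itself. Write $E\preceq F$ if $F\subset\overline E$. A
\emph{flag} is a chain of components. Every full flag has the form
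$\cD=F_0\prec\dots\prec F_r$, where $r$ is the rational rank, and we call
$j$ the \emph{depth} of $F_j$. There are finitely many flags modulo
$\Gamma$.

Let $P_F$ be the stabiliser of $F$ and $W_F$ its unipotent radical. Let
$U_F$ be the centre of $W_F$, written additively where convenient, and
$C_F\subset U_F$ the associated symmetric cone. If $E\preceq F$ then
$U_E\subset U_F$ and $C_E\subset\overline C_F$. The intersections with
$\Gamma$ are $\Gamma_F$, $W_F(\ZZ)$ and $U_F(\ZZ)$, and we put
$\bG_F=\Gamma_F/W_F(\ZZ)$. There is a $P_F$-equivariant map
$$
\cD\to C_F\times F,\qquad z\mapsto(y,\tau),
$$
whose fibres are the $W_F$-orbits, and $\bG_F$ acts properly on
$C_F\times F$. If a linear form $\xi$ lies in the open dual cone $C_F^*$,
then $\xi([\ ,\ ])$ is a symplectic form on $V_F=W_F/U_F$.

If $G^0$ is $\QQ$-simple, let $\nu_F$ be the power of the characteristic
function of $C_F$ whose degree of homogeneity is the depth of $F$. In
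general take the product of these functions over the $\QQ$-simple factors.
Define $\nu_F^*$ on $C_F^*$ in the same way. Both are products of positive
rational powers of the Jordan determinants $\det_i$ of the irreducible
factors of the cone. In the Siegel case both are the determinant.

The \emph{height} of $z$ is $b_F(z)=\log\nu_F(y)$. We normalise constants so
that $b_\cD=0$ and $b_{\gamma F}(\gamma z)=b_F(z)$ for $\gamma\in\Gamma$.
The heights are uniformly Lipschitz, and at each point only finitely many
exceed a given bound. If $E\preceq F\preceq H$, then $b_E$ is a function of
$y$ and $b_H-b_F$ is a function of $\tau$. The unipotent radical of the
stabiliser of a flag fixes each component that is comparable with all
members of the flag, and preserves its height.

For a full flag put $x_i=b_{F_i}-b_{F_{i-1}}$. Put $\alpha_i=x_i-x_{i+1}$
for $i<r$, and $\alpha_r=x_r$. Fix $z_0\in\cD$. We use the following form of
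reduction theory \cite{Bo}.

\smallskip\noindent
{\bf (R1)} The stabiliser $P_0$ of a full flag contains a split torus
$\{a(x):x\in\RR^r\}$ such that $a(x)$ translates the coordinates $(x_i)$ by
$x$. Its roots are among $\pm x_i/2$ and $(\pm x_i\pm x_l)/2$. Let
$h_j=(1,\dots,1,0,\dots,0)$, with $j$ ones. The Lie algebras
$\mathfrak w_{F_j}$ and $\mathfrak u_{F_j}$ are the sums of the root spaces
whose value on $h_j$ is positive, respectively equal to $1$. Modulo
$W_{F_j}$, the group $a(\RR h_j)$ depends only on $F_j$ and is central in
$P_{F_j}$. Every $z$ can be written as $\delta g\,a(x(z))z_0$, with
$\delta\in\Gamma\cap P_0$ and $g$ in a fixed compact subset of $P_0$.

\smallskip\noindent
{\bf (R2)} Call a full flag containing a flag $\cF$ \emph{$\cF$-reduced} at
$z$ if $\alpha_i(z)\ge-C_1$ for each depth $i\geq1$ not occurring in $\cF$.
For suitable $C_1$ and $C_2$ such a flag always exists. Any two of them have
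the same $x_i(z)$ up to a bounded error, and they have the same $j$-th
member if $\alpha_j(z)\ge C_2$ for one of them.

\smallskip
For $\QQ$-simple groups, (R2) is the theory of Siegel sets for the Levi
quotient of the stabiliser of $\cF$. In general one applies this to each
factor, and merges the resulting flags in order of decreasing $x_i$ between
consecutive members of $\cF$.

\subsection{Jacobi forms}

Let $\Xi_F$ be the set of $\xi\in C_F^*$ with $\be(\xi(u))=\chi(u)$ for all
$u\in U_F(\ZZ)$. For $\xi\in\Xi_F$ consider the holomorphic sections $f$ of
$\cL^k$ that satisfy
$$
u^*f=\be(\xi(u))f\quad(u\in U_F),\qquad w^*f=\chi(w)f\quad(w\in W_F(\ZZ)).
$$
Over $\tau\in F$ these are theta functions on an abelian variety $A_\tau$,
which as a real manifold is $W_F(\ZZ)U_F\bs W_F$. They are therefore the
sections of a vector bundle $\Theta_{k,\xi}$ on $F$, whose rank is the
Pfaffian of $\xi([\ ,\ ])$. The stabiliser $\bG_{F,\xi}$ of $\xi$ acts on
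$F$ as an arithmetic group, and on this bundle by
$\chi(\gamma)^{-1}\gamma^*$. The invariant sections are the Jacobi forms of
index $\xi$.

In Siegel domain coordinates, the image on $C_F\times F$ of the measure
$\|f\|^2dz$ on $W_F(\ZZ)\bs\cD$ is a product
\begin{equation}\label{product}
\mu_{k,\xi}(dy)\cdot\|f(\tau)\|^2d\tau,\qquad
\mu_{k,\xi}(dy)=\mathrm{const}\cdot
\prod_i\det\nolimits_i(y)^{c_ik-c_i'}e^{-4\pi\xi(y)}dy,
\end{equation}
with $c_i>0$. We take $\mu_{k,\xi}$ to have mass $1$, which fixes the metric
on $\Theta_{k,\xi}$. The theta functions with characteristics form a
holomorphic orthogonal frame, all of the same length. Thus, isometrically,
\begin{equation}\label{theta}
\Theta_{k,\xi}\cong\CC^{m}\otimes\cL_F^k\otimes\mathcal H^{-1/2},
\end{equation}
where $\cL_F$ is the positive bundle induced by $\cL$ and $\mathcal H$ is
the Hodge line bundle of the family $A_\tau$. So Section~\ref{sec2} applies.
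By Fourier expansion, the holomorphic $L^2$ sections on $W_F(\ZZ)\bs\cD$
form the orthogonal sum, over $\xi\in\Xi_F$, of those of $\Theta_{k,\xi}$ on
$F$. No other $\xi$ occur, since for them the measure in (\ref{product}) is
infinite.

The mean of $\xi(y)$ under $\mu_{k,\xi}$ is $O(k)$. Since the cone is
homogeneous,
$$
M_k(s)=\int\bigl(\nu_F(y)\nu_F^*(\xi)\bigr)^s\mu_{k,\xi}(dy)
$$
is independent of $\xi$. It is a quotient of gamma functions of the cone
\cite{FK}. For large $k$ it is therefore holomorphic in any given vertical
strip, and there
\begin{equation}\label{moment}
M_k(0)=1,\qquad|M_k(s)|\le M_k(\Re s)=O(k^{j\Re s}),
\end{equation}
where $j$ is the depth of $F$.

\subsection{Zeta functions}

We put $\Ell_k(F,\xi)=\Ell(\bG_{F,\xi},\Theta_{k,\xi})$ and
$$
\zeta_{F,k}(s)=\sum_{\xi\in\Xi_F/\Gamma_F}\Ell_k(F,\xi)\,\nu_F^*(\xi)^{-s}.
$$
For $F=\cD$ there is only the index $\xi=0$, and we write $\Ell_k(\cD)$.

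Let $\sigma\in\bG_{F,\xi}$ fix $\tau$, and let $\sigma^*$ act on the fibre
of $\cL_F$ by $\lambda^{-1}$. Let $T$ be a component of $A_\tau^\sigma$, of
dimension $d$. Choose a lift $\gamma_T\in\Gamma_F$ of $\sigma$ that fixes a
point above $T$ in the universal cover of $A_\tau$. Its unipotent part $u_T$
lies in $U_F(\QQ)$. The holomorphic Lefschetz formula on $A_\tau$ gives
\begin{equation}\label{lefschetz}
\operatorname{tr}\bigl(\sigma\,|\,\Theta_{k,\xi}(\tau)\bigr)=\lambda^{-k}
\sum_T\frac{\be(\xi(u_T))\deg_\xi T}
{\chi(\gamma_T)\det(1-\sigma|\mathcal N_T)}.
\end{equation}
Here $\deg_\xi T$ is the integral of $\xi([\ ,\ ])^d/d!$ over $T$, which is
a polynomial in $\xi$.

\begin{lemma}\label{zeta}
The series $\zeta_{F,k}(s)$ converges for large $\Re s$, and is a
quasi-polynomial in $k$ of degree at most $n$. Its coefficients continue
meromorphically to $\CC$, with finitely many poles in each right half-plane
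and polynomial growth in vertical strips. Moreover
$\sum_{\xi\in\Xi_F/\Gamma_F}\rank\Theta_{k,\xi}\cdot\nu_F^*(\xi)^{-A}$
converges for large $A$.
\end{lemma}
\begin{proof}
By \cite[Ch.~II]{AMRT}, $C_F^*$ is the disjoint union of finitely many
$\Gamma_F$-orbits of relatively open rational simplicial cones. After
barycentric subdivision, the stabiliser of each cone fixes it pointwise. On
one cone the group $\bG_{F,\xi}$ is then constant, and by (\ref{theta}) and
(\ref{lefschetz}) the number $\Ell_k(F,\xi)$ is a quasi-polynomial in
$(k,\xi)$.

The points of $\Xi_F$ in the cone fall into finitely many sets
$\{\xi_0+\sum m_iv_i: m_i\in\ZZ_{\ge0}\}$, on each of which the dependence
on $m$ is polynomial. Here $\xi_0\in C_F^*$ and $v_i\in\overline{C_F^*}$.
Mixed determinants of semipositive elements are nonnegative. So a power of
$\nu_F^*$ is a polynomial $P(m)$ with nonnegative coefficients, in which
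every variable occurs. This gives the convergence. Sargos \cite{Sar} proved
that for such a $P$, and any monomial $Q$, the series
$\sum_{m_i\ge1}Q(m)P(m)^{-s}$ has a continuation with the stated properties.
We apply this after separating the terms according to which $m_i$ vanish.
\end{proof}

The proof also shows that only finitely many groups $\bG_{F,\xi}$ occur up
to conjugacy. We may therefore use Lemma~\ref{elliptic} uniformly in $\xi$.

\section{Computation of dimensions}\label{sec4}

\subsection{Truncation}

Choose real parameters $t=(t_F)$, depending only on the $\Gamma$-orbit of
$F$, with $t_\cD=0$. Put $\ell_F=b_F-t_F$. We let $t$ vary in the open box
$\cB$ given by $|t_F-T_0\,j(2r-j)|<1$, where $j\ge1$ is the depth of $F$ and
$T_0=C_2+6$.

Let $\mathcal P$ be one of the sets $\{E: E\preceq F\}$ or
$\{E: E\succeq F\}$. For $F=\cD$ the latter is the set of all components.
Call $E\in\mathcal P$ \emph{dominant} at $z$ if $\ell_E(z)\ge\ell_{E'}(z)$
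for all $E'\in\mathcal P$ comparable with $E$. Call it \emph{almost
dominant} if these inequalities hold up to an error of $1$.

\begin{lemma}\label{chain}
Any two elements of $\mathcal P$ that are almost dominant at $z$ are
comparable. Hence almost every $z$ has a unique dominant element, namely the
one that maximises $\ell_E(z)$.
\end{lemma}
\begin{proof}
The components $\cD$ and $F$ are comparable with all of $\mathcal P$. Let
$E\ne\cD,F$ be almost dominant, of depth $j$, and take an $\{E,F\}$-reduced
flag. The neighbours of $E=F_j$ in it lie in $\mathcal P$. For $j<r$ we get
$$
\alpha_j=2b_{F_j}-b_{F_{j-1}}-b_{F_{j+1}}
\ge2t_{F_j}-t_{F_{j-1}}-t_{F_{j+1}}-2\ge C_2,
$$
and for $j=r$ we get $\alpha_r\ge t_{F_r}-t_{F_{r-1}}-1\ge C_2$. So the flag
is $\{F\}$-reduced, and by (R2) every $\{F\}$-reduced flag contains $E$.
Finally, two distinct comparable components tie only on a null set.
\end{proof}

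From now on $k$ is large and $R=\sqrt k$. We write $\approx$ for equality up
to $O(e^{-c\sqrt k})$, uniformly for $t\in\cB$. For $E\preceq F\preceq H$
let $X(E,F,H)$ be the set where $E$ is dominant among the components
$\preceq F$, where $H$ is dominant among those $\succeq F$, and where
$$
\ell_F\ge0,\qquad\ell_E\le R,\qquad\ell_H-\ell_F\le R.
$$
For fixed $F$ these sets partition, up to a null set, the inverse image
$\Omega_F\subset\cD$ of $\Omega'\times\Omega''\subset C_F\times F$, where
\begin{align*}
\Omega'&=\{y:\ \ell_F\ge0,\ \ell_E\le R\text{ for all }E\preceq F\},\\
\Omega''&=\{\tau:\ \ell_H-\ell_F\le R\text{ for all }H\succeq F\}.
\end{align*}
Similarly the sets $X(F,F,F)$ partition the set where all $\ell_F\le R$.

\begin{lemma}\label{size}
{\rm(i)} The set $\Omega_F$ lies within distance $O(R)$ of $\Gamma_Fz_0$.

{\rm(ii)} If $E\preceq F$ has depth $j\ge1$ and $\xi\in\Xi_F$, then
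$\xi(y)\ge c\exp(b_E/j)$ on $\cD$.
\end{lemma}
\begin{proof}
(i) Let $F$ have depth $f$ and take an $\{F\}$-reduced flag. Up to bounded
errors we have $R\ge x_1\ge\dots\ge x_f$ and $x_1+\dots+x_f\ge0$, and also
$R\ge x_{f+1}\ge\dots\ge x_r\ge0$. So $x=O(R)$, and we apply (R1).

(ii) Take an $\{E,F\}$-reduced flag, so that $b_E\le jx_1+C$. After a
translation by $\Gamma$, write $z=\delta g\,a(x)z_0$ as in (R1). Fix
$u_1\in C_{F_1}\cap\Gamma$. In the order defined by $\overline C_F$ we have
$y(z_0)\ge cu_1$ and $gu_1\ge cu_1$, while $a(x)u_1=e^{x_1}u_1$. Hence
$y\ge ce^{x_1}\delta u_1$. The number $\xi(\delta u_1)$ is a positive
rational whose denominator divides the order of $\chi$.
\end{proof}

By (i), the volume of $\Gamma_F\bs\Omega_F$ is $e^{O(R)}$. Also, for
$z\in\Omega_F$, at most $e^{O(R+d)}$ elements of $\Gamma$ move $z$ by less
than $d$. So (\ref{decay}) shows that the sums and integrals below converge
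absolutely, and that for fixed $\varepsilon>0$
\begin{equation}\label{far}
\int_{\Gamma_F\bs\Omega_F}\
\sum_{\gamma\in\Gamma,\ d(z,\gamma z)\ge\varepsilon}|K_\gamma(z)|\,dz\approx0.
\end{equation}

\subsection{The elements that contribute}

\begin{lemma}\label{near}
There is an $\varepsilon>0$, independent of $k$ and $t$, such that the
following hold for $\gamma\in\Gamma$ with $d(z,\gamma z)<\varepsilon$.

{\rm(i)} If $z\in X(F,F,F)$, then $\gamma$ stabilises $F$ and acts on it
with finite order.

{\rm(ii)} If $z\in X(E,F,H)$ and $\gamma\in\Gamma_F$ has finite order modulo
$U_F$, then $\gamma$ stabilises $E$ and $H$ and acts on $E$ with finite
order.
\end{lemma}
\begin{proof}
In (i), $\gamma F$ is dominant among all components at $\gamma z$, hence
almost dominant at $z$. It has the same depth as $F$, so $\gamma F=F$ by
Lemma~\ref{chain}. The same argument gives $\gamma E=E$ and $\gamma H=H$ in
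(ii).

In (i), the point $\tau$ lies in a fixed compact set modulo $\Gamma_F$,
because the $x_i$ with $i$ greater than the depth of $F$ are bounded on an
$\{F\}$-reduced flag. The map $z\mapsto\tau$ is Lipschitz, and $\Gamma_F$
acts on $F$ through a discrete group. So for small $\varepsilon$ the element
$\gamma$ has a fixed point in $F$, and acts with finite order.

In (ii), we have $\gamma^m=\exp u\in U_F(\ZZ)$ with $m$ bounded. It suffices
to show that $u\in\mathfrak w_E$. Let $e<f$ be the depths of $E$ and $F$,
the case $E=F$ being trivial, and take an $\{E,F\}$-reduced flag. Dominance
of $E$ gives $x_{e+1}\le C$, so $x_i\le C$ for $e<i\le f$. After a
translation by $\Gamma$ we have $z=g\,a(x)z_0$. The weights of
$\mathfrak u_F/(\mathfrak u_F\cap\mathfrak w_E)$ are $(x_i+x_l)/2$ with
$e<i,l\le f$, and the image of $U_F(\ZZ)$ in this space is a lattice. If
$u\notin\mathfrak w_E$, it follows that $\mathrm{Ad}(g\,a(x))^{-1}u$ has norm
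at least $c$. As $U_F$ acts freely and properly, $d(z,\gamma^mz)$ is then
bounded below. This is impossible for small $\varepsilon$.
\end{proof}

\begin{lemma}\label{cancel}
Let $W_F(\ZZ)\subset\Delta\subset\Gamma_F$, and let $X\subset\cD$ be
invariant under $\Delta W_F$. Let $\Sigma\subset\Delta$ be stable under
conjugation by $\Delta$ and multiplication by $U_F(\ZZ)$, and suppose that
its elements act on $F$ with finite order. If
$\int_{\Delta\bs X}\sum_{\gamma\in\Sigma}K_\gamma$ converges absolutely, it
is unchanged on omitting all $\gamma$ of infinite order modulo $U_F$.
\end{lemma}
\begin{proof}
Drop the subscript $F$. The conjugacy class of $\gamma$ in $\Delta/U(\ZZ)$
contributes
\begin{equation}\label{class}
\int_{\Delta_\gamma\bs X}\Psi_\gamma,\qquad
\Psi_\gamma=\sum_{u\in U(\ZZ)}K_{\gamma u},
\end{equation}
where $\Delta_\gamma$ is the centraliser of $\gamma$ modulo $U(\ZZ)$. Let
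$W_\gamma$ be the inverse image of $V^\gamma$ in $W$. It is normalised by
$\Delta_\gamma$ and meets it in a lattice, so we may average $\Psi_\gamma$
over $W_\gamma$.

Apply Godement's formula to $U(\ZZ)$ and expand in Fourier series. This
gives $\Psi_\gamma=\sum_{\xi\in\Xi}\Psi_{\gamma,\xi}$, where
$\Psi_{\gamma,\xi}$ is (\ref{kernel}) formed with the sections on which $U$
acts by $\be\circ\xi$. The group $W$ acts unitarily on these sections. The
map $\kappa(w)=\gamma w\gamma^{-1}w^{-1}$ is a homomorphism $W_\gamma\to U$,
and $\gamma w=\kappa(w)w\gamma$ gives
$$
\Psi_{\gamma,\xi}(wz)=\be(\xi(\kappa(w)))\Psi_{\gamma,\xi}(z).
$$
So the average vanishes unless $\xi\circ\kappa=0$ for some $\xi\in C^*$.

In that case $\gamma$ fixes $\xi$, and so acts with finite order on $U$ as
well as on $F$. Hence some power $w_0$ of $\gamma$ lies in $W$, and clearly
$w_0\in W_\gamma$. Since $\gamma$ centralises $W_\gamma/\ker\xi$, so does
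$w_0$. But $\xi([\ ,\ ])$ is nondegenerate on $V^\gamma$, because $\gamma$
acts on $V$ symplectically and with finite order. Therefore $w_0\in U$.
\end{proof}

With $\Delta=\Gamma_E\cap\Gamma_F\cap\Gamma_H$, define
$$
J(E,F,H)=\int_{\Delta\bs X(E,F,H)}\sum_\gamma K_\gamma,
$$
where the sum is over the $\gamma\in\Delta$ of finite order modulo $U_E$.
Define also
$$
\Phi_F=\sum_{\xi\in\Xi_F/\Gamma_F}\Ell_k(F,\xi)\,
\mu_{k,\xi}\{y:\nu_F(y)\ge e^{t_F}\},\qquad\Phi_\cD=\Ell_k(\cD).
$$

\begin{proposition}\label{compare}
We have
$$
\dim S_k(\Gamma,\chi)\approx\sum_{F\bmod\Gamma}J(F,F,F),\qquad
\Phi_F\approx\sum_{(E,H)\bmod\Gamma_F}J(E,F,H).
$$
\end{proposition}
\begin{proof}
The dimension is the integral over $\Gamma\bs\cD$ of
$\sum_f\|f\|^2=\sum_{\gamma\in\Gamma}K_\gamma$, where $f$ runs through an
orthonormal basis of $S_k(\Gamma,\chi)$. First consider the set where $F$ is
dominant among all components and $\ell_F>R$. There $\xi(y)\ge ce^{R/r}$ by
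Lemma~\ref{size}. Replace $y$ by $e^{-1/r}y$. This multiplies the density of
each $\mu_{k,\xi}$ by at least $\exp(ce^{R/r}-Ck)$. On the resulting set $F$
is almost dominant, so by Lemma~\ref{chain} its quotient by $\Gamma_F$
embeds in $\Gamma\bs\cD$. By Parseval's identity and (\ref{product}), each
of the $O(k^n)$ forms $f$ thus has mass at most $\exp(Ck-ce^{R/r})$ on the
original set, which is negligible. What remains is the union of the sets
$X(F,F,F)$. The first formula now follows from (\ref{far}),
Lemma~\ref{near}(i) and Lemma~\ref{cancel}.

For the second formula, consider the integral over $\Gamma_F\bs\Omega_F$ of
the sum of $K_\gamma$ over all $\gamma\in\Gamma_F$ of finite order modulo
$W_F$. Apply Godement's formula to $W_F(\ZZ)$ and integrate over the
$W_F$-orbits. Only indices $\xi$ fixed by $\gamma$ survive, and by
(\ref{product}) the integral is
\begin{equation}\label{unfold}
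\sum_{\xi\in\Xi_F/\Gamma_F}\mu_{k,\xi}(\Omega')
\sum_\sigma\int_{Z(\sigma)\bs\Omega''}K_\sigma.
\end{equation}
Here $\sigma$ runs through the classes of finite order in $\bG_{F,\xi}$, and
$K_\sigma$ is the kernel for $\Theta_{k,\xi}$.

The complement of $\Omega''$ is at distance at least $cR-C$ from the orbit
of a base point. So by Lemma~\ref{elliptic} the inner sum is
$$
\Ell_k(F,\xi)+O(k^ne^{-cR}\rank\Theta_{k,\xi}),\qquad\text{with}\quad
\Ell_k(F,\xi)=O(k^n\rank\Theta_{k,\xi}).
$$
Markov's inequality and (\ref{moment}) give, for any fixed $A>0$,
$$
\mu_{k,\xi}\{\ell_F\ge0\}=O(k^{2rA}\nu_F^*(\xi)^{-2A}).
$$
On $\{\ell_F\ge0\}\setminus\Omega'$ we have $\xi(y)\ge ce^{R/r}$, so this
set also has measure $O(ke^{-R/r})$. Taking the geometric mean of the two
bounds, its measure is $O(k^{rA+1}e^{-cR}\nu_F^*(\xi)^{-A})$. By
Lemma~\ref{zeta} we can sum these errors over $\xi$. Hence (\ref{unfold}) is
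$\approx\Phi_F$.

On the other hand, Lemma~\ref{cancel} restricts the original sum to elements
of finite order modulo $U_F$. Divide $\Omega_F$ into the sets $X(E,F,H)$. By
(\ref{far}) and Lemma~\ref{near}(ii), on each of them we need keep only the
$\gamma\in\Delta$ that act on $E$ with finite order. A second application of
Lemma~\ref{cancel}, now for $E$, leaves $J(E,F,H)$.
\end{proof}

\subsection{The main formula}

The terms with $E=F=H$ occur in both parts of Proposition~\ref{compare}. The
others are controlled by the following lemma.

\begin{lemma}\label{scale}
If $E\ne H$, then $J(E,F,H)$ is a finite sum of functions $J_\gamma(t)$
satisfying $J_\gamma(t+\theta v)=e^{-\beta\theta}J_\gamma(t)$ whenever $t$
and $t+\theta v$ lie in $\cB$. The vectors $v$ and the numbers $\beta$ are
independent of $k$, and $\beta>0$.
\end{lemma}
\begin{proof}
There are finitely many classes of finite order in $\Delta/U_E(\ZZ)$. Let
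$J_\gamma$ be the contribution (\ref{class}) of one of them, with $U=U_E$.
The Jordan decomposition of $\gamma$ is $\sigma u$, where $\sigma$ has
finite order and $u\in U_E$. Let $P=P_E\cap P_F\cap P_H$. Its unipotent
radical $N=W_EW_FW_H$ centralises $U_E$, because
$U_E\subset U_F\subset U_H$.

Let $e<h$ be the depths of $E$ and $H$. For a full flag through $E,F,H$ put
$a_\theta=a(\theta(h_h-h_e))$. By (R1) this centralises $U_E$ and is central
in $P/N$. By Mostow's theorem on Levi subgroups, we may conjugate it by an
element of $N$ so that it commutes with $\sigma$. If $F'$ has depth $j$ and
is comparable with $E$, $F$ and $H$, then $a_\theta$ fixes $F'$ and
increases $b_{F'}$ by $\theta v_{F'}$, where
$$
v_{F'}=\min(j,h)-\min(j,e).
$$
Only such $F'$ occur in the definition of $X_t=X(E,F,H)$. Thus $X_t$ is
invariant under $N$, and $a_\theta X_t=X_{t+\theta v}$.

Both $N^\sigma$ and $a_\theta$ commute with every element of $\gamma U_E$,
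so they preserve $\Psi_\gamma$. Average $\Psi_\gamma$ over $U_E$. The result
is invariant under $a_\theta$ and under $\Delta_\gamma N_\gamma$, where
$N_\gamma=N^\sigma U_E$ is the centraliser of $\gamma$ in $N$ modulo $U_E$.
Commutators of $a_\theta$ with $\Delta_\gamma$ lie in $N_\gamma$. Hence
$\Delta_\gamma$ and $a_\theta^{-1}\Delta_\gamma a_\theta$ are both lattices
in $\Delta_\gamma N_\gamma$, and the ratio of their covolumes is
$\det(\mathrm{Ad}\,a_\theta|\mathfrak n_\gamma)=e^{\beta\theta}$, say.
Substituting $a_\theta z$ for $z$ gives
$J_\gamma(t+\theta v)=e^{-\beta\theta}J_\gamma(t)$.

To see that $\beta>0$, filter $\mathfrak n_\gamma$ with quotients
$\mathfrak u_E$, $V_E^\sigma$ and $(\mathfrak n/\mathfrak w_E)^\sigma$. On
the first, $a_\theta$ acts trivially. On the second it has determinant $1$,
since it preserves $\xi([\ ,\ ])$ for a $\sigma$-invariant $\xi\in C_E^*$.
The roots in $\mathfrak n/\mathfrak w_E$ vanish on $h_e$ and are nonnegative
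on $h_h$, so on the third all weights are nonnegative. Finally $\sigma$
fixes a point of $C_H$. Its image in
$\mathfrak u_H/(\mathfrak u_H\cap\mathfrak w_E)$ is a diagonal Peirce
component of a positive definite element, and so is nonzero. This image is a
$\sigma$-invariant vector of weight $1$.
\end{proof}

\begin{theorem}[Main formula]\label{main}
Let $\Gamma$ be an arithmetic group acting on a bounded symmetric domain
$\cD$, and let $\chi$ be a character of finite order. The functions
$\zeta_{F,k}(s)$ are regular at $s=0$, and for all $k>p$
$$
\dim S_k(\Gamma,\chi)=\Ell_k(\cD)+
\sum_{F\ne\cD,\ F\bmod\Gamma}\zeta_{F,k}(0).
$$
\end{theorem}
\begin{proof}
By Proposition~\ref{compare}, $\sum_F\Phi_F-\dim S_k(\Gamma,\chi)$ is
$\approx$ a sum of the functions $J_\gamma$ of Lemma~\ref{scale}. We
integrate this against a test function $\psi=Q(\partial)\psi_0$, where $Q$
is a polynomial and $\psi_0\in C_c^\infty(\cB)$. For $\mathbf s=(s_F)$ put
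$$
\hat\psi(\mathbf s)=\int\psi(t)e^{-\mathbf s\cdot t}dt
=Q(\mathbf s)\hat\psi_0(\mathbf s),
$$
and let $\hat\psi_F(s)$ be the restriction of $\hat\psi$ to the $s_F$-axis.

Fix $A>n$ so that no pole in Lemma~\ref{zeta} lies on the line $\Re s=-A$.
Let $Q$ be the product of two kinds of factor. The first are the
$v\cdot\mathbf s-\beta$, one for each $J_\gamma$. The second are the
$s_F-s_0$, where $s_0\ne0$ runs with multiplicity through the poles of the
coefficients of $\zeta_{F,k}$ in $\Re s>-A$. Then $Q$ is independent of $k$,
and $\int\psi J_\gamma=0$ by parts. Since $Q(0)\ne0$, we can still prescribe
any finite jet of $\hat\psi$ at $0$.

For $F\ne\cD$ and large $A'$, Mellin inversion gives
$$
\int\psi\,\Phi_F\,dt=\frac1{2\pi i}\int_{\Re s=A'}
\zeta_{F,k}(s)M_k(s)\hat\psi_F(s)\frac{ds}s.
$$
The function $\hat\psi_F$ decays rapidly on vertical lines, so we can move
the contour to $\Re s=-A$. We meet only the pole at $0$, and by
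(\ref{moment}) the new integral is $O(k^{n-A})$. Thus, as $k\to\infty$,
\begin{equation}\label{final}
\hat\psi(0)\bigl(\dim S_k(\Gamma,\chi)-\Ell_k(\cD)\bigr)
=\sum_{F\ne\cD}\Res_{s=0}\frac{\zeta_{F,k}(s)M_k(s)\hat\psi_F(s)}s+o(1).
\end{equation}

Suppose that some $\zeta_{F,k}$ has a pole at $0$. Choose $F$ and $k$ for
which its order $m$ is greatest, and take
$\hat\psi=s_F^m+O(|\mathbf s|^{m+1})$. Then (\ref{final}) says that the
coefficient of $s^{-m}$ in $\zeta_{F,k}$ tends to $0$. This coefficient is a
quasi-polynomial in $k$, so it vanishes identically, a contradiction.

Now take $\hat\psi(0)=1$. Then (\ref{final}) is the asserted formula up to
$o(1)$. By Lemmas~\ref{quasi} and~\ref{zeta} both sides are
quasi-polynomials for $k>p$, so they are equal.
\end{proof}

\section{Applications}\label{sec5}

Let $L$ be any lattice of signature $(2,n)$ with $n\ge1$, and let
$\Gamma\subset\Orth^+(L\otimes\QQ)$ be arithmetic. The domain $\cD$ is open
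in the quadric $\mathcal Q\subset\mathbb P(L\otimes\CC)$, and we take
$\cL=\mathcal O(-1)$. The weight is then the arithmetic weight of
\cite{GHS}, and $p=n$. We describe the three kinds of term in
Theorem~\ref{main}, writing $e(\cdot)$ for the orbifold Euler number.

\subsection{The interior}

Let $\gamma\in\Gamma$ have finite order. Put $d=\dim\cD^\gamma$, and let
$\gamma w=\lambda w$ for $[w]\in\cD^\gamma$. The part $\mathcal Q_\gamma$ of
$\mathcal Q$ lying in the $\lambda$-eigenspace is a quadric if
$\lambda=\pm1$, and is $\mathbb P^d$ otherwise. Put
$$
v(\gamma)=|e(Z(\gamma))|/e(\mathcal Q_\gamma).
$$
If $\lambda=\pm1$ and $d\ge1$, this is, up to an index, the volume computed
in \cite{GHS} for the lattice $L\cap\ker(\gamma-\lambda)$. If $\lambda$ is
not real, it is the volume of a unitary group, for which see \cite{Pr}.

\begin{proposition}\label{interior}
Summing over the conjugacy classes of finite order, we have
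$$
\Ell_k(\cD)=\sum_\gamma(-1)^{d+1}\frac{v(\gamma)}{\chi(\gamma)}
\Res_{x=1/\lambda}\frac{(1-x^2)\,x^{k-1}}{\det(1-x\gamma)}.
$$
\end{proposition}
\begin{proof}
The traces of $\gamma$ on $H^0(\mathcal Q,\mathcal O(l))$ have generating
function $(1-x^2)/\det(1-x\gamma)$. In the Lefschetz formula on
$\mathcal Q$, the contribution of $\mathcal Q_\gamma$ is the part of the
form $\lambda^l$ times a polynomial in $l$. It is therefore minus the
residue at $1/\lambda$ of $x^{-l-1}$ times the generating function. Put
$l=-k$ and multiply by the proportionality factor $(-1)^dv(\gamma)$. (If
$\mathcal Q_\gamma$ consists of two points, they contribute equally.)
\end{proof}

\subsection{Boundary curves}

Let $F$ correspond to an isotropic plane $I$. Identify $U_F(\ZZ)$ with $\ZZ$
so that $C_F=\RR_{>0}$. Then $\Xi_F=\{\alpha,\alpha+1,\dots\}$ with
$0<\alpha\le1$. Let $\sigma\in\bG_F$ have finite order. Let $\lambda$ be its
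eigenvalue on a line $\tau\in F^\sigma$ in $I\otimes\CC$, and let $\mu$ run
through its eigenvalues on $I^\perp/I$. Put
$$
\epsilon_\sigma=\begin{cases}
\frac12|e(Z(\sigma))|\,(k-\frac n2)&\text{if }\lambda=\pm1,\\[2pt]
|Z(\sigma)|^{-1}(1-\lambda^{-2})^{-1}&\text{otherwise.}
\end{cases}
$$

\begin{proposition}\label{curves}
In the notation of {\rm(\ref{lefschetz})}, choose $m\ge1$ so that all $mu_T$
are integers. Then
$$
\zeta_{F,k}(0)=-\sum_{\sigma,T}
\frac{\epsilon_\sigma\lambda^{-k}\deg_1T}
{\chi(\gamma_T)\prod_{\mu\ne\lambda}(1-\mu/\lambda)}\cdot\frac{m^d}{d+1}
\sum_{j=0}^{m-1}\be((\alpha+j)u_T)\,B_{d+1}\Bigl(\frac{\alpha+j}m\Bigr).
$$
Here $\sigma$ runs through the conjugacy classes of finite order, and
$d=\dim T$.
\end{proposition}
\begin{proof}
The tangent space of $A_\tau$ is $\mathrm{Hom}(\tau,(I^\perp/I)\otimes\CC)$,
so the line bundle in (\ref{theta}) has weight $k-(n-2)/2$. Hence
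$I(\sigma)$ is $\epsilon_\sigma$ times the trace (\ref{lefschetz}). Now
$\deg_\xi T=\xi^d\deg_1T$. Sum over each class of $\xi$ modulo $m$, using
the value $\zeta(-d,x)=-B_{d+1}(x)/(d+1)$ of the Hurwitz zeta function.
\end{proof}

\subsection{Boundary points}

Let $F$ correspond to an isotropic line. Then $U_F^*$ carries a form $q$ of
signature $(1,n-1)$, and $\nu_F^*$ is a constant times a power of $q$. The
number $\Ell_k(F,\xi)$ is $0$ if the stabiliser of $\xi$ forces the Fourier
coefficient of index $\xi$ to vanish, and is $1$ otherwise. It depends only
on the parity of $k$. By (\ref{lefschetz}), $\zeta_{F,k}(0)$ is the value at
$0$ of the sum, over the classes $\sigma$ of finite order in $\bG_F$, of the
series
$$
\zeta_\sigma(s)=\sum_{\xi\in(M\cap C_F^*)/Z(\sigma)}
\frac{\phi(\xi)}{|Z(\sigma)_\xi|}\,q(\xi)^{-s}.
$$
Here $M$ is the rational fixed space of $\sigma$, of signature
$(1,\rho-1)$, and $\phi$ is a periodic function supported on a lattice in
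$M$. It is given by (\ref{lefschetz}) on the lattice coset containing
$\Xi_F\cap M$, and is zero elsewhere.

For $\rho\le2$ the value $\zeta_\sigma(0)$ is given by the formulae of
Hurwitz and Shintani \cite{Sh2}. For $\rho\ge4$ it can be read off from
Siegel's theorem, as follows. Let $v$ be the volume of the hyperbolic
orbifold defined by $Z(\sigma)$, divided by the volume of $S^{\rho-1}$. This
is a Hirzebruch-Mumford volume in signature $(1,\rho-1)$, again covered by
\cite{GHS}. Let $\delta(m)$ be the product of the local densities with which
$q$ represents $m$, weighted by $\phi$ and taken for the self-dual measure.

\begin{proposition}\label{points}
If $\rho\ge5$ is odd, then $\zeta_\sigma(0)=(-1)^{(\rho+1)/2}\,v\,\phi(0)$.
If $\rho=2l\ge4$, then
$$
\zeta_\sigma(s)=\frac{(2\pi)^l\,v}{(l-1)!\,L^S(l,\eta)}
\sum_\psi I_\psi(s)\,L^S(s+1-l,\psi)\,L^S(s,\eta\psi).
$$
Here $S$ is the set of bad primes of $(q,\phi)$, the character $\eta$
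belongs to $(-1)^l\det M$, and $\psi$ runs through finitely many Dirichlet
characters. The local factor $I_\psi$, defined in the proof, is a rational
function of the $p^{-s}$ with $p\in S$.
\end{proposition}
\begin{proof}
For $\rho\ge4$, Siegel's theorem \cite{Si,We}, applied to the spin group
with strong approximation, says that the coefficient of $m^{-s}$ in
$\zeta_\sigma$ is
$$
v\,(2\pi)^{\rho/2}\,\Gamma(\rho/2)^{-1}m^{\rho/2-1}\delta(m).
$$
Both sides scale with the index on passing to a commensurable group, so no
congruence hypothesis is needed.

For odd $\rho\ge5$, this number is $(-1)^{(\rho-1)/2}v$ times the $m$-th
coefficient of a holomorphic Eisenstein series of weight $\rho/2$ with
constant term $\phi(0)$ \cite{BK}. By Hecke's argument, the Dirichlet series
of a modular form takes at $0$ the negative of its constant term.

For even $\rho$ write $m=m_Sm'$, where $m_S$ involves only primes in $S$ and
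$m'$ is prime to $S$. The densities outside $S$ multiply to
$L^S(l,\eta)^{-1}\sum_{a|m'}\eta(a)a^{1-l}$. Those in $S$ are periodic in
$m'$, with a period independent of $m_S$, so their product can be written as
$\sum_\psi\delta_\psi(m_S)\psi(m')$. Summing over $m'$ gives the formula,
with $I_\psi(s)=\sum\delta_\psi(m_S)m_S^{l-1-s}$. This is an Igusa local
zeta function, and so is rational.
\end{proof}

\subsection{The second term, and Siegel modular forms}

For $n\ge3$ the boundary terms are $O(k)$. The only elements with $d\ge n-1$
are $\pm1$ and those $\gamma$ for which $\lambda=\pm1$ and $\lambda\gamma$
is a reflection. Proposition~\ref{interior} therefore gives the next term
in (\ref{GHS}).

\begin{corollary}
Let $n\ge3$, and assume that $(-1)^k=\chi(-1)$ if $-1\in\Gamma$. Then
$$
\dim S_k(\Gamma,\chi)=\vol_{HM}(\Gamma)\Bigl(\binom kn+\binom{k-1}n\Bigr)
+\binom{k-1}{n-1}\sum_\gamma\lambda^k\chi(\gamma)v(\gamma)+O(k^{n-2}),
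$$
where the sum is over the conjugacy classes with $d=n-1$.
\end{corollary}

Finally, we check all the kinds of term on $\Gamma=\Sp(2,\ZZ)/\pm1$, acting
on $2U\oplus\langle-2\rangle$. Take $k$ even and $\chi=1$, put
$\kappa=k-\frac32$, and keep the terms with $\lambda=\pm1$, which are those
that do not oscillate. From the classical list of fixed loci in genus two
one finds the following contributions.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{ll}
\text{identity}&\frac1{8640}\kappa(\kappa^2-\frac14)\\
\text{fixed surfaces}&\frac7{1152}(\kappa^2-\frac14)\\
\text{fixed curves}&(\frac1{96}+\frac1{64}+\frac1{27})\kappa\\
\text{fixed points}&\frac1{16}+\frac1{36}+\frac1{128}+\frac1{108}\\
\text{boundary curve}&\frac1{12}(\zeta(-1)+\zeta(0))\kappa\\
\text{boundary point}&\frac1{48}+\frac1{16}+\frac1{32}-\frac18-\frac16
\end{array}
$$
The last line comes from the five classes of finite order in
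$\mathrm{PGL}(2,\ZZ)$, and its first entry is Shintani's value \cite{Sh1}.
The total is
$$
\frac{\kappa^3}{8640}+\frac{7\kappa^2}{1152}+\frac{499\kappa}{34560}
-\frac{985}{13824}.
$$
This agrees with the non-oscillating part of the coefficient of $x^k$ in
Igusa's series \cite{Ig} for the cusp forms of even weight,
$$
\frac1{(1-x^4)(1-x^6)}\Bigl(\frac1{(1-x^{10})(1-x^{12})}-1\Bigr).
$$

\end{document}
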